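\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, mathtools, amsthm}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{color}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cdef}[1]{\textsf{{\color{blue}#1}}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\Qbar}{\bar{\QQ}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
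\newcommand{\fr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diam}{diam}

\title{Counting number fields of small degree by their adjoint polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How many number fields of degree $n$ have discriminant at most $X$? By counting
the candidates for the smallest defining polynomial, Schmidt showed that there
are $O(X^{(n+2)/4})$. In degrees $7\le n\le 94$, later work has lowered his
exponent by less than $1/(2n-2)$. We lower it by $1/2$: for every $n\ge7$ there
are $O(X^{n/4+\eps})$ such fields. In particular, there are $O(X^{7/4+\eps})$
fields of degree seven.

The proof uses a short vector in the inverse different to attach to each field a
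second polynomial, of degree $n-2$. We show that this polynomial, together with
an ideal and a square class in the field that it defines, nearly determines the
original field.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N_n(X)$ be the number of isomorphism classes of number fields $K$ of degree
$n$ with $|\Disc(K)|\le X$. Suppose that $K$ is \cdef{primitive}, meaning that
its only proper subfield is $\QQ$. The \cdef{$\AA^1$-height} of $K$ is the least
value of $\max_i|c_i|^{1/i}$ over the polynomials
$x^n+c_1x^{n-1}+\dots+c_n\in\ZZ[x]$ that define $K$. By Minkowski's theorem it is
$O(X^{1/(2n-2)})$. Up to translation there are $O(T^{(n-1)(n+2)/2})$ polynomials
of height at most $T$, and this leads to Schmidt's bound
$N_n(X)\ll X^{(n+2)/4}$ \cite{Schmidt}. In this article we improve that bound by a
factor of $X^{1/2-\eps}$.

\begin{theorem}\label{thm:main}
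For every $n\ge7$ and $\eps>0$, we have
\[
  N_n(X)\ll_{n,\eps}X^{n/4+\eps}.
\]
\end{theorem}

The theorem comes from an estimate in which the discriminant and the height are
bounded independently. It is stronger than the count of all polynomials whenever
$X\le T^{3n-3-2\eps}$.

\begin{theorem}\label{thm:two}
Let $n\ge7$, $\eps>0$ and $X,T\ge1$. The number of primitive fields of degree $n$
with $|\Disc(K)|\le X$ and $\AA^1$-height at most $T$ is
\[
  \ll_{n,\eps}X\,T^{(n-1)(n-4)/2+\eps}.
\]
\end{theorem}

\subsection{History and motivation}
It is conjectured that $N_n(X)\sim c_nX$ for each $n\ge2$. This is classical for
$n=2$. It was proved for $n=3$ by Davenport and Heilbronn \cite{DH}, for $n=4$ by
Cohen, Diaz y Diaz and Olivier \cite{CDO} and Bhargava \cite{B4}, and for $n=5$
by Bhargava \cite{B5}. For large $n$, Schmidt's bound was superseded by work of
Ellenberg and Venkatesh \cite{EV}, Couveignes \cite{Cou}, and Lemke Oliver and
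Thorne \cite{LOT}. The last of these papers gives the exponent $O((\log n)^2)$,
and beats Schmidt's bound once $n\ge95$.

In smaller degree progress has been slower. Anderson, Gafni, Hughes, Lemke Oliver,
Lowry-Duda, Thorne, Wang and Zhang \cite{AGH} lowered Schmidt's exponent by
$1/(4n-4)-\eps$. Independently, Bhargava, Shankar and Wang \cite{BSW} lowered it by
slightly less than $1/(2n-2)$. Theirs is the best published bound that we know of
for $7\le n\le94$. Ignoring $\eps$, the exponents compare as follows.
\[
\begin{array}{l|cccc}
 n & 7 & 8 & 9 & 10\\ \hline
 \text{Schmidt} & 2.25 & 2.5 & 2.75 & 3\\
 \text{Bhargava--Shankar--Wang} & 2.168 & 2.430 & 2.688 & 2.945\\
 \text{Theorem \ref{thm:main}} & 1.75 & 2 & 2.25 & 2.5
\end{array}
\]

Our starting point is the paper \cite{AGL} of Arango-Pi\~neros, Gundlach, Lemke
Oliver, McGown, Sawin, Serrano L\'opez, Shankar and Varma. They count fields
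asymptotically by the size of the smallest defining binary form, and they view
heights of this kind as a route to counting by discriminant. Their work shows
that, in degree at least three, a typical small polynomial is determined by its
field up to the obvious equivalences. For monic polynomials, see \cite{BSW1}. So
the waste in Schmidt's argument does not come from counting a field many times.
It comes from the fact that a typical polynomial of height $T$ defines a field
whose discriminant is near $T^{n(n-1)}$, whereas we want those for which it is near
$T^{2n-2}$.

The papers \cite{AGH,BSW} exploit this through tail estimates for polynomials whose
discriminant has a large square factor, building on \cite{BSW1}. Those estimates
save at most a factor of $T$. We take from these papers the observation that the
index of $\ZZ[\alpha]$ in $\OO_K$ ought to be used. We use it in a different way, by
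comparing two fields with each other, and save a factor of $T^{n-1-\eps}$.

\begin{remark}
Theorem \ref{thm:main} falls well short of the conjecture, and for large $n$ it is
weaker than \cite{LOT}. It says nothing about $n=6$: the hypothesis $n\ge7$ is used
in Lemmas \ref{lem:spread}, \ref{lem:linear} and \ref{lem:group}.
\end{remark}

\subsection{Background}\label{sec:background}
Fix $n\ge7$ and put $w\coloneqq n-2$. Throughout, $\eps>0$ is small, $T$ is large
in terms of $n$ and $\eps$, and constants implied by $\ll$ may depend on $n$ and
$\eps$. We write $A\lessapprox B$ for $A\ll T^{O(\eps)}B$. Constants in exponents
depend only on $n$.

For each place $v$ of $\QQ$, fix an extension of $|\cdot|_v$ to $\Qbar$. Put
$T_\infty\coloneqq T$, and $T_p\coloneqq1$ for primes $p$. In an estimate at a
single place $v$, we write $A\preceq B$ if $A\le CB$, where $C$ depends only on
$n$ and \emph{equals $1$ when $v$ is a prime greater than $n$}. Such estimates can
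be multiplied over all places.

We use three standard facts.
\begin{enumerate}[(F1)]
\item If $0\ne N\in\ZZ$ and $|N|\le T^{O(1)}$, then there are $\lessapprox1$ positive
  integers up to $T^{O(1)}$ all of whose prime factors divide $N$. A constant
  raised to the number of prime factors of $N$ is also $\lessapprox1$.
\item For $g=\sum_ig_i(x-z)^i$ and $r>0$, put $\|g\|_{z,r}\coloneqq\max_i|g_i|_vr^i$.
  For polynomials of bounded degree,
  $\|gh\|_{z,r}\preceq\|g\|_{z,r}\|h\|_{z,r}\preceq\|gh\|_{z,r}$ (Gauss, Gelfond).
\item If $\alpha$ is an algebraic integer with minimal polynomial $f$ of degree
  $n$, then $\Tr(\alpha^i/f'(\alpha))=0$ for $0\le i\le n-2$, and the trace dual of
  $\ZZ[\alpha]$ is $f'(\alpha)^{-1}\ZZ[\alpha]$ (Euler).
\end{enumerate}

Let $K$ be primitive of degree $n$. We write $\beta_1,\dots,\beta_n\in\Qbar$ for the
conjugates of $\beta\in K$, and put
$\diam_v(\beta)\coloneqq\max_{s,t}|\beta_s-\beta_t|_v$. Then $\diam_\infty$ is a
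norm on the lattice $\OO_K/\ZZ$, which has rank $n-1$ and covolume
$\asymp|\Disc(K)|^{1/2}$. Let $\lambda(K)$ be the length of a shortest nonzero
vector, and call $\alpha\in\OO_K$ a \cdef{minimal generator} if
$\diam_\infty(\alpha)=\lambda(K)$. The number $\lambda(K)$ is comparable to the
$\AA^1$-height, and
\begin{equation}\label{eq:minkowski}
  1\le\lambda(K)\ll|\Disc(K)|^{1/(2n-2)}.
\end{equation}

\subsection{Strategy of proof}
Take $X\asymp T^{2n-2}$, and let $f$ be the minimal polynomial of a minimal
generator $\alpha$ of size about $T$. We think of $f=0$ as a curve on the
arithmetic surface $\operatorname{Spec}\ZZ[x]$. Typically $\ZZ[\alpha]$ has very
large index in $\OO_K$, so this curve has very many nodes. As in the classical theory
of plane curves, we pass an \emph{adjoint} curve $a=0$ through the nodes. A short
vector in the inverse different provides such an $a$, monic of degree $n-2$ and of
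height about $T$.

Let $\gamma$ be a root of $a$. The two curves meet doubly at each node, so
$(f(\gamma))=\fm^2\fr$, where the ideal $\fr$ has norm only about $T^{n-2}$ (Section
\ref{sec:adjoint}). The \emph{type} of $f$ records $a$, the ideal $\fr$, the square
class of $f(\gamma)$, and a little local information. The $2$-torsion in the class
group of $\QQ(\gamma)$ is small on average, and it follows that there are
$\lessapprox T^{n(n-1)/2-2}$ types (Section \ref{sec:types}).

Now let $f_1$ and $f_2$ have the same type. Then $f_1f_2$ has a square root
$G\in\QQ[x]$ modulo $a^2$, of degree less than $2n-4$. Consider the rational numbers
\[
  \sum_{a(\gamma)=0}\Res_{x=\gamma}\frac{x^i\sqrt{f_1(x)f_2(x)}}{a(x)^2}.
\]
Their size is about $T^{i+5-n}$. They are nearly integral, because $f_1'$ and $f_2'$
vanish at the respective nodes. So they are zero for $i\le n-6$, which says that
$\deg G\le n$ (Section \ref{sec:root}). Hence
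\[
  f_1f_2=G^2-\Delta a^2\qquad\text{with }\deg\Delta\le4.
\]
In particular $\Delta(\alpha)$ is a square in the field defined by $f_1$. This
condition is restrictive enough to show that each type contains $\lessapprox T^2$
polynomials (Section \ref{sec:unique}).

The local estimates in this argument deteriorate when three or more roots of $f$
are close together at some place. We begin by removing the polynomials for which
this happens too often.

\section{Special polynomials}\label{sec:special}

Let $\mathcal P(T)$ be the set of monic separable $f\in\ZZ[x]$ of degree $n$ whose
complex roots lie within $T$ of each other. Given $f\in\mathcal P(T)$, a place $v$
and a root $\alpha$, list the numbers $|\alpha-\alpha'|_v/T_v$, where $\alpha'$ runs
over the roots of $f$, as $0=\delta_1<\delta_2\le\dots\le\delta_n\le1$. We define the
\cdef{clustering} of $f$ by
\[
  \cC(f)\coloneqq\prod_v\cC_v(f),\qquad
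  \cC_v(f)\coloneqq\max_\alpha\prod_{j=3}^n\delta_j^{-j}.
\]
It is invariant under translation by $\ZZ$. Since
$\delta_2^2\ge|\Disc(f)|_v\,T_v^{-n(n-1)}$, we have $1\le\cC(f)\le T^{O(1)}$.

\subsection{Polynomials whose roots cluster}

\begin{proposition}\label{prop:cluster}
Let $0<\Sigma\le T^{n-1}$. Up to translation by $\ZZ$, the number of
$f\in\mathcal P(T)$ with $\cC(f)\ge\Sigma$ is $\lessapprox T^{(n-1)(n+2)/2}/\Sigma$.
\end{proposition}

\begin{proof}
Translate so that $f=x^n+c_1x^{n-1}+\dots+c_n$ has $0\le c_1<n$. Then $c_i\ll T^i$,
and we must save a factor of $\Sigma$ over the trivial count.

At each place $v$, choose a root $\alpha$ attaining $\cC_v(f)$, and put
\[
  M_{0,v}^{-1}\coloneqq\delta_3^3\delta_4\cdots\delta_n,\qquad
  M_{k,v}^{-1}\coloneqq\delta_{k+2}^2\delta_{k+3}\cdots\delta_n\quad(1\le k\le n-2).
\]
These numbers satisfy $M_{0,v}\ge M_{1,v}\ge\cdots$ and
$\prod_kM_{k,v}=\delta_3^{-2}\cC_v(f)$.

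We claim that $f^{(k+1)}$ has a root $z$ with
\begin{equation}\label{eq:critical}
  |f^{(k)}(z)/k!|_v\preceq T_v^{n-k}/M_{k,v}.
\end{equation}
Let $j=\max(3,k+2)$, choose $u$ with $|u|_v=\delta_jT_v$, and set $g(x)=f(\alpha+ux)$.
The coefficients of $g$ are $\preceq T_v^n\delta_j^j\delta_{j+1}\cdots\delta_n$.
Moreover, $g$ has a monic factor of degree $k+2$ whose roots lie in the unit disc.
Long division by this factor shows that every coefficient of $g$ is $\preceq$ the
largest coefficient of $g$ in degree at least $k+2$. So the constant term of
$g^{(k+1)}$ is $\preceq$ the largest of its other coefficients, and $g^{(k+1)}$ has a
root $x_0$ with $|x_0|_v\preceq1$. The point $z=\alpha+ux_0$ satisfies
\eqref{eq:critical}.

Round $M_{k,p}$ up to a power of $p$ and $M_{k,\infty}$ up to a power of $2$, and let
$M_k$ be the product of the rounded values over all places. Let $P$ be the product
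of the primes with $\cC_p(f)>1$. We have
\begin{equation}\label{eq:Mk}
  M_0\ge M_1\ge\dots\ge M_{n-2},\qquad M_1\ge P,\qquad \prod_kM_k\ge P\,\cC(f).
\end{equation}
To see the last inequality, let $p\mid P$ and let $j$ be largest with $\delta_j<1$.
Then $1<M_{j-2,p}\le\delta_3^{-2}$. This factor is rounded up to at least $p$, and the
others have product at least $\cC_p(f)$.

Given $P$, there are $\lessapprox1$ possibilities for the rounded values, by (F1). The
coefficients $c_1,\dots,c_{n-k-1}$ determine both $f^{(k+1)}$ and
$f^{(k)}/k!-c_{n-k}$. Once they and the rounded values are fixed,
\eqref{eq:critical} therefore confines $c_{n-k}$ to $O(1)$ intervals and to $O(1)$
residue classes modulo a power of each $p\mid P$. The number of choices for
$c_{n-k}$ is thus
\begin{equation}\label{eq:choices}
  \lessapprox T^{n-k}/\min(M_k,T^{n-k}).
\end{equation}

Suppose first that $M_0\ge T^{n-1}$. Here we eliminate $c_n$, as in the geometric
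sieve \cite{Bgeo}. The resultant of $f'$ and $f''$ does not involve $c_n$, and it is
divisible by $P$. It vanishes for only $O(1)$ values of $c_{n-1}$ once
$c_1,\dots,c_{n-2}$ are given, which saves $T^{n-1}$. When it does not vanish,
$c_1,\dots,c_{n-1}$ leave $\lessapprox1$ choices for $P$, and \eqref{eq:choices} with
$k=0$ saves $T^{n-1}$.

Suppose next that $M_0<T^{n-1}$, and fix $P$ and the rounded values. If
$M_k\le T^{n-k}$ for all $k$, then \eqref{eq:Mk} and \eqref{eq:choices} save
$P\Sigma$. Otherwise $M_k>T^{n-k}$ for some $k$ with $2\le k\le n-2$. Then
$c_{n-1}$ saves $M_1\ge P$, and each of the $k$ coefficients
$c_n,c_{n-2},\dots,c_{n-k}$ saves at least $T^{n-k}$. As $k(n-k)\ge n-1$, we again save
$P\Sigma$. Summing over $P\le T^{O(1)}$ costs only a logarithm.
\end{proof}

\subsection{Well-spread sets of roots}
Let $f\in\mathcal P(T)$, and let $\diam_v(f)$ be the largest $v$-adic distance between
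two roots of $f$. Put
\[
  E_{k,v}\coloneqq
  \begin{cases}
    1&\text{if }k\le3,\\
    T_v/\diam_v(f)&\text{if }k=4,\\
    \cC_v(f)^{1/(2n-2)}&\text{if }k=5,\\
    \cC_v(f)^{(k-5)/n}&\text{if }6\le k\le n.
  \end{cases}
\]

\begin{lemma}\label{lem:spread}
For each place $v$ and each $4\le k\le n$, there is a set $A$ of $k$ roots of $f$ with
the following property. If $d_1\le\dots\le d_k$ are the $v$-adic distances from any
root of $f$ to the elements of $A$, then
\[
  \prod_{i=4}^k\frac{T_v}{d_i}\preceq E_{k,v}.
\]
\end{lemma}

\begin{proof}
For $k=4$, take any $A$ containing two roots at distance $\diam_v(f)$. Let $k\ge5$. We
may assume that the distance on the roots is an ultrametric. Indeed, at $v=\infty$
we can replace the distance between two roots by the least possible length of the
longest step in a chain of roots joining them. This changes distances by a factor
of at most $n$.

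Order the roots so that every ball is an interval, always listing the largest
sub-ball first. A ball with more than $n/2$ elements is then an initial segment. Let
$A$ consist of the roots in positions $\lceil in/k\rceil$ for $1\le i\le k$. A ball with
$j$ elements contains at most $\lceil jk/n\rceil$ elements of $A$, and exactly
$\lfloor jk/n\rfloor$ if $j>n/2$.

Let $B(r)$ be the ball of radius $r$ about the given root. Put
$\omega(j)=3+4+\dots+j$, with $\omega(j)=0$ for $j\le2$. Then
\[
  \log\prod_{i=4}^k\frac{T_v}{d_i}=\int_0^{T_v}\max\bigl(0,\#(A\cap B(r))-3\bigr)\frac{dr}{r},
  \qquad
  \log\prod_{j=3}^n\delta_j^{-j}=\int_0^{T_v}\omega(\#B(r))\frac{dr}{r}.
\]
It remains to compare the integrands. Suppose that a ball with $j$ elements contains
$t+3\ge4$ elements of $A$. Then $j\ge4$ and $\omega(j)=j(j+1)/2-3\ge3j/2$.

If $j\le n/2$, then $jk>3n$ forces $k\ge7$, and
$nt\le jk-2n\le j(k-4)\le\frac32j(k-5)\le(k-5)\omega(j)$.

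If $j>n/2$ and $k\ge6$, then $nt\le jk-3n\le(6j-21)+(k-6)j\le(k-5)\omega(j)$, because
$j^2-11j+36>0$.

If $j>n/2$ and $k=5$, we need $(2n-2)t\le\omega(j)$. Either $t=2$ and $j=n$, and the
inequality reads $n^2-7n+2\ge0$. Or $t=1$ and $j\ge4n/5$, so that $j\ge6$ and
$2n-2\le\frac52j-2\le\omega(j)$.
\end{proof}

\section{The adjoint polynomial}\label{sec:adjoint}

From now on we fix $Y$ with $1\le Y\le T^{n-1}$, and consider primitive fields $K$ of
degree $n$ with
\begin{equation}\label{eq:family}
  T/2<\lambda(K)\le T,\qquad|\Disc(K)|\le YT^{2n-2}.
\end{equation}
Let $\alpha$ be a minimal generator of $K$, let $f\in\mathcal P(T)$ be its minimal
polynomial, and let $\fd^{-1}$ be the inverse different. For $\xi\in\fd^{-1}$, put
\[
  a_\xi(x)\coloneqq f(x)\sum_{s=1}^n\frac{\xi_s}{x-\alpha_s}.
\]
The coefficients of $f(x)/(x-\alpha)$ lie in $\OO_K$, so $a_\xi\in\ZZ[x]$. Also
$a_\xi(\alpha)=\xi f'(\alpha)$. If $\Tr(\xi)=0$ and $\Tr(\xi\alpha)=1$, then $a=a_\xi$ is
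monic of degree $w=n-2$, and we call it an \cdef{adjoint} of $f$. Its set $S$ of
\cdef{bad places} consists of $\infty$ and the primes dividing $n!\Disc(a)$. For
$I\subseteq\{1,\dots,n\}$, write $\xi_I\coloneqq\sum_{s\in I}\xi_s$.

\subsection{Choosing an adjoint}

\begin{proposition}\label{prop:adjoint}
After translating $\alpha$ by an integer, we can find an adjoint $a=a_\xi$ and numbers
$\kappa_v\ge1$, for $v\in S$, such that:
\begin{enumerate}[(i)]
\item $a$ is irreducible, and the sum of its roots lies in $[0,w)$;
\item $|\xi_s|_\infty\lessapprox T^{-1}$ for all $s$, and $\prod_{v\in S}\kappa_v\lessapprox1$;
\item for $v\in S$, every root of $af$ has absolute value at most $\kappa_vT_v$, and
  $|\xi_I|_v\ge(\kappa_vT_v)^{-1}$ for every nonempty proper subset $I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Translate first so that $|\alpha_s|_\infty\ll T$. Extend $\beta^{(1)}=\alpha$ to a reduced
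basis $\beta^{(1)},\dots,\beta^{(n-1)}$ of $\OO_K/\ZZ$, with lengths $\lambda_i$. Then
$T/2<\lambda_1\le\lambda_i\le T^{O(1)}$. The dual basis $\xi^{(1)},\dots,\xi^{(n-1)}$ of
the trace zero part of $\fd^{-1}$ satisfies $|\xi^{(i)}_s|_\infty\ll1/\lambda_i$. Take
\[
  \xi=\xi^{(1)}+\sum_{i=2}^{n-1}x_i\xi^{(i)},
\]
where the $x_i$ are independent random integers, uniform in $[1,J_i]$, with
$J_i=\lceil T^\eps\lambda_i/\lambda_1\rceil\ge T^\eps$. Then $a=a_\xi$ is an adjoint and
$|\xi_s|_\infty\lessapprox T^{-1}$. The coefficient of $x^{w-i}$ in $a$ is
$\lessapprox T^i$, so the complex roots of $a$ are $\lessapprox T$.

\emph{Irreducibility.} Choose a prime $\ell\ll\log T$ that does not divide $\Disc(f)$.
Since $a(\alpha)=\xi f'(\alpha)$, the map $(x_i)\bmod\ell\mapsto a\bmod\ell$ is injective.
It is therefore a bijection onto the monic polynomials of degree $w$ over
$\mathbf F_\ell$. So $a$ is irreducible with probability at least $1/(2w)-o(1)$.

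We now fix $I$ and show that $\xi_I$ obeys the required lower bounds with probability
$1-o(1)$. Choose $s\in I$ and $t\notin I$. Expanding the indicator function of $I$ in the
basis $1,\beta^{(1)},\dots,\beta^{(n-1)}$ of $\Qbar^n$ gives
\begin{equation}\label{eq:indicator}
  1=\sum_{i=1}^{n-1}\xi_I^{(i)}\bigl(\beta^{(i)}_s-\beta^{(i)}_t\bigr).
\end{equation}

\emph{The infinite place.} If $J_i|\xi_I^{(i)}|_\infty\ge1/(2n^2T)$ for some $i\ge2$, then
varying $x_i$ shows that $|\xi_I|_\infty\ge T^{-1-\eps}$ with probability
$1-O(T^{-\eps})$. If there is no such $i$, then \eqref{eq:indicator} forces
$|\xi^{(1)}_I|_\infty\ge1/(nT)$, and so $|\xi_I|_\infty\ge1/(2nT)$ always. In particular
$\xi_I\ne0$ with probability $1-o(1)$. In that case $\Disc(K)\xi_I$ is a nonzero algebraic
integer of bounded degree with conjugates of size $T^{O(1)}$. Hence
$|\xi_I|_p\ge T^{-C}$ for all $p$, where $C$ depends only on $n$.

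\emph{The finite places.} If $|\xi^{(i)}_I|_p<1$ for all $i\ge2$, then
$|\xi_I|_p=|\xi_I^{(1)}|_p\ge1$ by \eqref{eq:indicator}. So it suffices to fix $i\ge2$ with
$\xi_I^{(i)}\ne0$ and to treat the primes with $|\xi^{(i)}_I|_p\ge1$. The polynomial
\[
  a^*\coloneqq a-\bigl(\xi_I/\xi_I^{(i)}\bigr)\,a_{\xi^{(i)}}
\]
does not depend on $x_i$. As the other $x_j$ range over $\Qbar$, it sweeps out an affine
hyperplane in the space of monic polynomials of degree $w$. The discriminant is
absolutely irreducible and not linear, so it does not vanish identically on this
hyperplane. Thus $\Disc(a^*)\ne0$ with probability $1-O(T^{-\eps})$.

Condition on values of the $x_j$, $j\ne i$, for which this holds. Then $\Disc(a^*)$ has
bounded degree and logarithmic height $O(\log T)$. So the set $S^*$ of those primes under
consideration with $p\le n$ or $|\Disc(a^*)|_p<1$ has $O(\log T)$ elements. If
$|\xi_I|_p<1$, then $a^*$ and $a$ have the same reduction at $p$. Hence every $p\in S$
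under consideration with $|\xi_I|_p<1$ lies in $S^*$.

For an integer $k\ge0$, the inequality $|\xi_I|_p<p^{-k}$ determines $x_i$ modulo
$p^{k+1}$, so it has probability at most $p^{-k-1}+T^{-\eps}$. Therefore
\[
  \mathbf E\sum_{p\in S^*}\min\bigl(\log^+|\xi_I|_p^{-1},\,C\log T\bigr)
  \ll\sum_{p\in S^*}\Bigl(\frac{\log p}{p}+\frac{\log T}{T^\eps}\Bigr)\ll\log\log T.
\]
By Markov's inequality, the sum is at most $\eps\log T$ with probability $1-o(1)$.

There are $O(1)$ pairs $(I,i)$, so some $\xi$ has all the properties above. Finally,
translate $\alpha$ by an integer of size $\lessapprox T$ to move the sum of the roots of
$a$ into $[0,w)$. This translates $f$ and $a$ together, and changes neither $\xi$ nor $S$.
We may then take $\kappa_\infty=T^{O(\eps)}$ and $\kappa_p=\max(1,\max_I|\xi_I|_p^{-1})$.
\end{proof}

For each field $K$ satisfying \eqref{eq:family}, we fix one such choice of $f$, $a$ and
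$(\kappa_v)$. Let $L=\QQ(\gamma)$, where $\gamma$ is a root of $a$, and let
$R=\ZZ[1/S][\gamma]$. Here $\ZZ[1/S]$ is obtained by inverting the primes in $S$, so $R$
is the ring of $S$-integers of $L$.

\subsection{The good primes}

\begin{lemma}\label{lem:good}
There are ideals $\fm$ and $\fr$ of $R$ such that
\[
  f(\gamma)R=\fm^2\fr,\qquad f'(\gamma)\in\fm,\qquad\Nm(\fr)\lessapprox YT^w.
\]
\end{lemma}

\begin{proof}
Let $\fc=\{g\in\ZZ[x]:g(\alpha)\in f'(\alpha)\fd^{-1}\}$. By (F3), this is an ideal of index
$m=[\OO_K:\ZZ[\alpha]]$ in $\ZZ[x]$. It contains $f'$ and every $a_\zeta$ with
$\zeta\in\fd^{-1}$. Let $\fm$ be the ideal of $R$ generated by the values $g(\gamma)$ for
$g\in\fc$. Then $f'(\gamma)\in\fm$. Since $a\in\fc$, the norm of $\fm$ is the prime-to-$S$
part of $m$.

Consider $y=f(\gamma)/(\gamma-\alpha)\in K\otimes L$, and take traces down to $L$. For every
$\zeta\in\fd^{-1}$ we have $\Tr(\zeta y)=a_\zeta(\gamma)\in\fm$. Hence $y\in\OO_K\otimes\fm$,
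and $\fm^2$ contains
\[
  \Tr(\xi y^2)=f(\gamma)^2\sum_s\frac{\xi_s}{(\gamma-\alpha_s)^2}
  =-f(\gamma)^2\,(a/f)'(\gamma)=-a'(\gamma)f(\gamma).
\]
As $a'(\gamma)$ is a unit of $R$, we can write $f(\gamma)R=\fm^2\fr$ with $\fr$ integral.
Finally,
\[
  |\Nm f(\gamma)|=|\Nm a(\alpha)|=m^2\,|\Disc(K)\Nm(\xi)|.
\]
So $\Nm(\fr)$ is the prime-to-$S$ part of the positive integer $|\Disc(K)\Nm(\xi)|$, which
is $\lessapprox YT^{2n-2}T^{-n}$.
\end{proof}

\subsection{The bad places}
Let $v\in S$, and let $\gamma$ be any root of $a$. Put
\[
  \rho=\rho_v(\gamma)\coloneqq\min_s|\gamma-\alpha_s|_v,\qquad
  \|g\|_\gamma\coloneqq\|g\|_{\gamma,\rho}.
\]
By (F2), we have $|f(\gamma)|_v\le\|f\|_\gamma\preceq|f(\gamma)|_v$. If $\alpha_s$ is a root of
$f$ nearest to $\gamma$, then for all $t$,
\begin{equation}\label{eq:nearest}
  \|x-\alpha_t\|_\gamma=|\gamma-\alpha_t|_v\succeq\max\bigl(\rho,|\alpha_s-\alpha_t|_v\bigr).
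\end{equation}

\begin{lemma}\label{lem:bad}
We have $\|f\|_\gamma\preceq\kappa_vT_v\,\rho\,\|a\|_\gamma$.
\end{lemma}

\begin{proof}
Expand $a/f$ in a Laurent series on a circle $|x-\gamma|_v=r$. If $v$ is finite, let $r$
decrease to $\rho$. If $v=\infty$, choose $r$ with $\rho<r\ll\rho$ so that the circle has
distance at least $\rho$ from every root of $f$. By Cauchy's estimate, the coefficient of
$(x-\gamma)^{-i}$ is $\preceq\rho^i\|a\|_\gamma/\|f\|_\gamma$ for $i=1,2$.

Let $I\ne\emptyset$ index the roots of $f$ inside the circle. The coefficient of
$(x-\gamma)^{-1}$ is $\xi_I$. If $I$ is a proper subset, we conclude by Proposition
\ref{prop:adjoint}(iii). Otherwise the coefficient of $(x-\gamma)^{-2}$ is $1$, and we
conclude because $\rho\preceq\kappa_vT_v$.
\end{proof}

\section{Counting types}\label{sec:types}

\subsection{Two-torsion in class groups}
We need a crude average of $2$-torsion over all monogenic orders of degree $w$. The
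proof uses the description of $2$-torsion classes by pairs of symmetric matrices
\cite{Wood}. It is a simplified form of the orbit counts in \cite{BG,HSV,Siad}, which give
far more precise results. We include it because we need to allow every irreducible
polynomial.

\begin{lemma}\label{lem:torsion}
Let $B\ge2$. As $a$ runs over the monic irreducible polynomials in $\ZZ[x]$ of degree $w$
whose complex roots have absolute value at most $B$, we have
\[
  \sum_a\#\Cl\bigl(\QQ[x]/(a)\bigr)[2]\ll B^{w(w+1)/2}(\log B)^w.
\]
\end{lemma}

\begin{proof}
The Picard group of $\ZZ[\gamma]$ surjects onto the class group of $\QQ(\gamma)$, so it has
at least as much $2$-torsion. Let $\fa$ be an invertible ideal of $\ZZ[\gamma]$ with
$\fa^2=(\nu)$. By (F3), the form $\langle y,z\rangle=\Tr(yz/\nu a'(\gamma))$ is integral and
unimodular on $\fa$. Give $\fa$ the Euclidean norm
$|y|^2=\sum_\sigma|\sigma y|^2/|\sigma(\nu a'(\gamma))|$, where $\sigma$ runs over the complex
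embeddings. Then $\fa$ has covolume $1$, and we have $|\langle y,z\rangle|\le|y||z|$ and
$|\gamma y|\le B|y|$.

Let $\mu_1\le\dots\le\mu_w$ be the successive minima, and take a basis with
$|e_i|\ll\mu_i$. The integer matrices $Q=(\langle e_i,e_j\rangle)$ and
$Q'=(\langle e_i,\gamma e_j\rangle)$ are symmetric, with
\begin{equation}\label{eq:gram}
  Q_{ij}\ll\mu_i\mu_j,\qquad Q'_{ij}\ll B\mu_i\mu_j.
\end{equation}
Since $\det Q\ne0$, we have $\mu_i\mu_{w+1-i}\gg1$. Since $\prod_i\mu_i\asymp1$, it follows
that $\mu_i\mu_{w+1-i}\asymp1$. No nonzero proper subspace of $\QQ(\gamma)$ is stable under
$\gamma$, so $\mu_{i+1}\ll B\mu_i$. Hence there are $O((\log B)^w)$ possible dyadic ranges for
$(\mu_i)$. Fix one of them.

The matrix $Q^{-1}Q'$ of multiplication by $\gamma$ determines $a$ and the class of $\fa$.
By adding multiples of $e_i$ to $e_j$ for $i<j$, we obtain $\gg\prod_{i<j}\mu_j/\mu_i$ bases
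with $|e_i|\ll\mu_i$. Two bases give the same pair $(Q,Q')$ only if they differ by an
isometry commuting with $\gamma$, that is, by $\pm1$. It therefore suffices to show that the
number of pairs satisfying \eqref{eq:gram} is
\begin{equation}\label{eq:pairs}
  \ll\prod_{i\le j}(1+\mu_i\mu_j)(1+B\mu_i\mu_j)\ll B^{w(w+1)/2}\prod_{i<j}\frac{\mu_j}{\mu_i}.
\end{equation}

Let $\Pi_1$ be the product of $\mu_i\mu_j$ over $i\le j$ with $i+j>w+1$, and let $\Pi_2$ be the
same product over $i<j$. A factor with $i+j\ge w+1$ is $\ll B(\mu_i\mu_j)^2$. Apart from the
powers of $B$, these factors contribute $\ll\Pi_1^2$. If $i+j\le w$, then $\mu_i\mu_{j+1}\ll1$
and $\mu_{j+1}\ll B\mu_j$, so the factor is $\ll B\,\mu_i\mu_j/(\mu_i\mu_{j+1})$. By the symmetry
$\mu_{w+1-i}\asymp\mu_i^{-1}$, these contribute $\ll\Pi_1^{-1}\Pi_2$. Finally, $\Pi_1\Pi_2$ is the
product of $\mu_i\mu_j\asymp\mu_j/\mu_{w+1-i}$ over all ordered pairs with $w+1-i<j$. This
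proves \eqref{eq:pairs}.
\end{proof}

\subsection{Types}
We regard elements of $L$ as functions on the set of roots of $a$. For each $a$ and each
class in $L^\times/L^{\times2}$, fix a representative $\nu$ and a square root of each of its
conjugates. For each of our polynomials $f$, write $f(\gamma)=\nu b^2$ with $b\in L$, and put
$\phi(\gamma)\coloneqq b(\gamma)\sqrt{\nu(\gamma)}$. Thus $\phi(\gamma)^2=f(\gamma)$ at every root
$\gamma$ of $a$.

\begin{definition}\label{def:type}
The \cdef{type} of $f$ consists of:
\begin{enumerate}[(a)]
\item the adjoint $a$, the ideal $\fr$, and the class of $f(\gamma)$ in $L^\times/L^{\times2}$;
\item for each $v\in S$ and each root $\gamma$ of $a$, the numbers $\rho_v(\gamma)$ and
  $|f(\gamma)|_v$, rounded down to powers of $2$ if $v=\infty$;
\item for each $v\in S$ and each pair of roots $\gamma,\gamma'$ of $a$, whether or not
  $|\phi(\gamma')-\phi(\gamma)|_v<|\phi(\gamma')+\phi(\gamma)|_v$.
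\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:types}
The fields satisfying \eqref{eq:family} give rise to $\lessapprox YT^{n(n-1)/2-2}$ types.
\end{proposition}

\begin{proof}
Fix $a$. By Lemma \ref{lem:good} and the divisor bound, there are $\lessapprox YT^w$ choices
for $\fr$. The ideal $\fr$ determines the parity of the valuation of $f(\gamma)$ at every prime
outside $S$. The square classes with even valuation outside $S$ form an extension of
$\Cl(R)[2]$ by $R^\times/R^{\times2}$. By (F1), this leaves $\lessapprox\#\Cl(L)[2]$ choices for the
class of $f(\gamma)$.

At a prime $p$ we have $|\Nm f(\gamma)|_p\le|f(\gamma)|_p\le\rho_p(\gamma)\le1$. The two numbers in
(b) are powers of $p$ whose exponents have bounded denominator, and
$|\Nm f(\gamma)|\le T^{O(1)}$. At infinity they lie between $T^{-O(1)}$ and $T^{O(1)}$. So (F1)
gives $\lessapprox1$ choices for (b), and also for (c).

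Each $a$ has at least $T$ translates whose roots are $\lessapprox T$. By Proposition
\ref{prop:adjoint}(i), distinct $a$ have no translate in common. So Lemma \ref{lem:torsion}
gives $\sum_a\#\Cl(L)[2]\lessapprox T^{w(w+1)/2-1}$. The result follows, because
$w(w+1)/2-1+w=n(n-1)/2-2$.
\end{proof}

\section{A square root modulo \texorpdfstring{$a^2$}{the square of the adjoint}}\label{sec:root}

Fix $0<\theta<1$, and take $\eps$ small in terms of $n$ and $\theta$. Call $f$
\cdef{unclustered} if
\begin{equation}\label{eq:unclustered}
  \cC(f)<T^{n-1-\theta}/Y.
\end{equation}
Let $f_1,f_2,\dots$ be the unclustered polynomials of one type. Unless we say otherwise, the
symbols $K$, $\alpha$, $\kappa_v$, $\rho$, $\|\cdot\|_\gamma$ and $E_{k,v}$ refer to $f_1$.

At each root $\gamma$ of $a$, extend $\phi_j(\gamma)$ to a formal power series $\phi_j$ in
$x-\gamma$ with $\phi_j^2=f_j$. Let $G_{jk}$ be the polynomial of degree less than $2w$ that is
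congruent to $\phi_j\phi_k$ modulo $(x-\gamma)^2$ at every root $\gamma$. Explicitly,
\begin{equation}\label{eq:hermite}
  G_{jk}(\gamma)=\nu b_jb_k,\qquad
  G_{jk}'(\gamma)=\frac{\nu b_jb_k}{2}\Bigl(\frac{f_j'(\gamma)}{f_j(\gamma)}+\frac{f_k'(\gamma)}{f_k(\gamma)}\Bigr).
\end{equation}
Both right-hand sides are elements of $L$, so $G_{jk}\in\QQ[x]$. Since $n<2w$, we have
$G_{jj}=f_j$. Let $\eta_{jk}$ be the coefficient of $x^n$ in $G_{jk}$. We write $\|\cdot\|_T$ for
the norm $\|\cdot\|_{0,T}$ at the infinite place.

\begin{proposition}\label{prop:root}
There are a set $\mathcal E\subset\QQ$ with $\#\mathcal E\lessapprox T^{1/2}$ and a positive
integer $P\lessapprox1$, depending on $f_1$ but not on $j$, such that for all $j$:
\begin{enumerate}[(i)]
\item $\deg G_{1j}\le n$;
\item $\eta_{1j}\in\mathcal E$;
\item if $\eta_{1j}=1$, then $PG_{1j}\in\ZZ[x]$ and $\|G_{1j}\|_T\lessapprox T^n$.
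\end{enumerate}
\end{proposition}

Any of the polynomials can play the role of $f_1$. For the proof, fix $j$, write $G=G_{1j}$,
and define a linear functional on $\Qbar[x]$ by
\[
  \Lambda(\pi)\coloneqq\sum_\gamma\Res_{x=\gamma}\frac{\pi\,\phi_1\phi_j}{a^2}
  =\sum_\gamma\Res_{x=\gamma}\frac{\pi G}{a^2}.
\]
By the residue theorem, the expansion of $G/a^2$ at infinity is
\begin{equation}\label{eq:expansion}
  G/a^2=\sum_{i\ge0}\Lambda(x^i)\,x^{-i-1}.
\end{equation}

\subsection{Local estimates}

\begin{lemma}\label{lem:integral}
We have $G\in\ZZ[1/S][x]$. Hence $\Lambda(x^i)\in\ZZ[1/S]$ for all $i$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:good} and \eqref{eq:hermite}, we have $G(\gamma)R=\fm_1\fm_j\fr$ and
$G'(\gamma)\in\fm_j+\fm_1\subseteq R$. Write $G=g+ah$ with $g$ and $h$ of degree less than $w$.
Then $g(\gamma)\in R=\ZZ[1/S][\gamma]$, so $g$ has coefficients in $\ZZ[1/S]$. The same follows for
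$h$, because $h(\gamma)=(G'(\gamma)-g'(\gamma))/a'(\gamma)\in R$.
\end{proof}

\begin{lemma}\label{lem:contour}
For $v\in S$ and $\deg\pi<2w$, we have
\[
  |\Lambda(\pi)|_v\preceq\kappa_v^2T_v^2\max_\gamma\frac{\rho_v(\gamma)^3\,\|\pi\|_\gamma}{\|f_1\|_\gamma}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bad}, it suffices to prove that
\begin{equation}\label{eq:contour}
  |\Lambda(\pi)|_v\preceq\max_\gamma\frac{\rho_v(\gamma)\,\|\pi\|_\gamma\,|f_1(\gamma)|_v}{\|a\|_\gamma^2}.
\end{equation}

Let $v=p$, and consider the discs $|x-\gamma|_p<|4|_p\,\rho_p(\gamma)$. Any two of them are equal
or disjoint. Let $i\in\{1,j\}$. By Definition \ref{def:type}(b), we have
$|f_i(x)/f_i(\gamma)-1|_p<|4|_p$ on the disc about $\gamma$. So the binomial series gives an
analytic square root $\psi_i$ of $f_i(x)/f_i(\gamma)$ there, with
$|\psi_i-1|_p<|2|_p=|\psi_i+1|_p$.

If $\gamma'$ is another root of $a$ in this disc, then
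$\phi_i(\gamma')=\pm\phi_i(\gamma)\psi_i(\gamma')$. The sign is $+$ exactly when the inequality in
Definition \ref{def:type}(c) holds, so it is the same for $i=1$ and $i=j$. Thus the series
$\phi_1\phi_j$ at the various roots in the disc are expansions of one analytic function, whose
absolute value is constantly $|f_1(\gamma)|_p$. The sum of the residues of
$\pi\phi_1\phi_j/a^2$ in the disc is the coefficient of $(x-\gamma)^{-1}$ in its Laurent
expansion near the boundary. Cauchy's estimate gives \eqref{eq:contour}.

Let $v=\infty$. Take $c>0$ small in terms of $n$, and let $\Omega$ be the union of the closed
discs $|x-\gamma|\le c\rho(\gamma)$. Since $|\rho(\gamma)-\rho(\gamma')|\le|\gamma-\gamma'|$, the
component of $\Omega$ containing $\gamma$ lies in the disc $|x-\gamma|<4nc\rho(\gamma)$. All roots
of $f_1f_j$ have distance at least $\rho(\gamma)/2$ from $\gamma$. So on this larger disc,
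$f_i(x)/f_i(\gamma)$ has a holomorphic square root $\psi_i$ with $|\psi_i-1|<\frac12$. The same
comparison of signs shows that $\phi_1\phi_j$ extends to a holomorphic function near $\Omega$.

Let $x\in\partial\Omega$ lie on the circle about $\gamma$. For every root $\gamma'$ of $a$ we have
$|x-\gamma'|\ge c\rho(\gamma')$, and hence $|x-\gamma'|\gg\max(\rho(\gamma),|\gamma-\gamma'|)$. So
$|a(x)|\gg\|a\|_\gamma$, while $|\pi(x)|\ll\|\pi\|_\gamma$ and $|\phi_1\phi_j(x)|\ll|f_1(\gamma)|$.
Integrating over $\partial\Omega$ gives \eqref{eq:contour}.
\end{proof}

\begin{lemma}\label{lem:test}
For each $v\in S$ and $0\le i<2w$, there is a monic polynomial $\pi_{i,v}$ of degree $i$,
independent of $j$, whose roots are roots of $f_1$ and which satisfies
\[
  |\Lambda(\pi_{i,v})|_v\preceq\kappa_v^{O(1)}\,T_v^{i+5-n}\,E_{n-i,v}.
\]
\end{lemma}

\begin{proof}
Put $k=n-i$. If $k\ge4$, take the set $A$ from Lemma \ref{lem:spread}, and let
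$\pi=f_1/\prod_{\alpha'\in A}(x-\alpha')$. Apply that lemma to a root of $f_1$ nearest to $\gamma$.
By (F2) and \eqref{eq:nearest},
\[
  \frac{\rho^3\|\pi\|_\gamma}{\|f_1\|_\gamma}\preceq\frac{\rho^3}{\prod_{\alpha'\in A}|\gamma-\alpha'|_v}
  \preceq\frac1{d_4\cdots d_k}\preceq T_v^{3-k}E_{k,v}.
\]
If $k\le3$, remove any three linear factors from $f_1$ and multiply by $(x-\alpha_1)^{3-k}$. The
same quotient is then $\preceq(\kappa_vT_v)^{3-k}$. In both cases, Lemma \ref{lem:contour} gives
the result.
\end{proof}

\subsection{Proof of Proposition \ref{prop:root}}
(i) We show by induction that $\Lambda(x^i)=0$ for $0\le i\le n-6$. Suppose that $\Lambda$ kills
all polynomials of degree less than $i$. Then $\Lambda(x^i)=\Lambda(\pi_{i,v})$ for every
$v\in S$. Put $k=n-i\ge6$. Lemmas \ref{lem:integral} and \ref{lem:test} and
\eqref{eq:unclustered} give
\[
  \prod_v|\Lambda(x^i)|_v\lessapprox T^{5-k}\,\cC(f_1)^{(k-5)/n}\le T^{-1/n}.
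\]
So the product is less than $1$, and the rational number $\Lambda(x^i)$ vanishes by the product
formula. By \eqref{eq:expansion}, $\deg G\le2w-(n-4)=n$.

(ii) By (i) and \eqref{eq:expansion}, we have $\eta_{1j}=\Lambda(x^{n-5})=\Lambda(\pi_{n-5,v})$ for
every $v\in S$. The same two lemmas give bounds $|\eta_{1j}|_v\le B_v$, independent of $j$, with
$\prod_vB_v\lessapprox\cC(f_1)^{1/(2n-2)}\le T^{1/2}$. At most $1+2\prod_vB_v$ rational numbers
satisfy these bounds.

(iii) Let $\tilde\Lambda$ be the difference between $\Lambda$ and the corresponding functional
for $j=1$. It is related to $G-f_1$ as in \eqref{eq:expansion}, and it satisfies the bounds of
Lemma \ref{lem:test}. Since $\deg(G-f_1)<n$, it kills the polynomials of degree at most $n-5$.
Write $x^i$ as $\pi_{i,v}$ plus terms of lower degree, and use Proposition
\ref{prop:adjoint}(iii) to bound their coefficients. By induction on $i$, we get
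\[
  |\tilde\Lambda(x^i)|_v\preceq\kappa_v^{O(1)}\,T_v^{i+5-n}\,E_{4,v}\qquad(v\in S,\ i<2w).
\]
Now $G-f_1$ is the polynomial part of $a^2\sum_{i<2w}\tilde\Lambda(x^i)x^{-i-1}$. As
$E_{4,\infty}\le2$, this gives $\|G\|_T\lessapprox T^n$.

Let $p\in S$, and let $p^e$ be the power of $p$ in the denominator of $G$. We have just shown
that $p^e\preceq\kappa_p^{O(1)}/\diam_p(\alpha)$. If $\diam_p(\alpha)\le p^{-t}$ for an integer
$t\ge1$, then $(n\alpha-\Tr\alpha)/p^t\in\OO_K$. As $\alpha$ is a primitive vector of
$\OO_K/\ZZ$, this forces $p^t\mid n$. So $1/\diam_p(\alpha)$ is bounded for $p\le n$. For $p>n$ it
is less than $p$, and hence at most $p^{1-1/n^2}$, because a difference of two roots has degree
less than $n^2$. In that case $p^{e-1+1/n^2}\le\kappa_p^{O(1)}$, which for $e\ge1$ implies
$p^{e/n^2}\le\kappa_p^{O(1)}$.

In all cases $p^e\preceq\kappa_p^{O(1)}$. Let $P$ be the product, over the primes $p\in S$, of the
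largest power of $p$ that obeys this bound. Then $P\lessapprox1$ and $PG\in\ZZ[x]$. \qed

\section{Near uniqueness of polynomials of a given type}\label{sec:unique}

We keep the notation of Section \ref{sec:root}. Our goal is the following.

\begin{proposition}\label{prop:unique}
Each type contains $\lessapprox T^2$ unclustered polynomials.
\end{proposition}

Let $V\subseteq\QQ[x]$ be the $\QQ$-span of the polynomials $G_{1j}$. For $g,h\in V$, let $g*h$ be
the polynomial of degree less than $2w$ with $f_1\cdot(g*h)\equiv gh\pmod{a^2}$. This product is
bilinear, and $G_{1j}*G_{1k}=G_{jk}$. In particular, $G_{1j}$ determines $f_j=G_{1j}*G_{1j}$. By
Proposition \ref{prop:root}(i), the polynomials $g$, $h$ and $g*h$ have degree at most $n$. So
\[
  \Delta(g,h)\coloneqq\frac{gh-f_1\cdot(g*h)}{a^2}
\]
is a polynomial of degree at most $4$. The linear map $y\colon V\to K$ given by
$y(g)=g(\alpha)/a(\alpha)$ has kernel $\QQ f_1$, and
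\begin{equation}\label{eq:square}
  y(g)\,y(h)=\Delta(g,h)(\alpha).
\end{equation}

\begin{lemma}\label{lem:dimension}
We have $\dim V\le4$.
\end{lemma}

\begin{proof}
Let $U=y(V)$ have dimension $d\ge1$, and put $U_i=U+\alpha U+\dots+\alpha^iU$. By
\eqref{eq:square} and (F3), the spaces $U$ and $U_{n-6}$ are orthogonal for the nondegenerate form
$\Tr(zz'/f_1'(\alpha))$ on $K$. So $\dim U_{n-6}\le n-d$. No nonzero proper subspace of $K$ is
stable under $\alpha$, so the chain $U_0\subseteq\dots\subseteq U_{n-6}$ is strictly increasing.
Hence $d+n-6\le n-d$, that is, $d\le3$.
\end{proof}

\begin{lemma}\label{lem:linear}
If $f_j=f_1+au$ with $u\in\QQ[x]$ of degree at most $1$, then $u=0$.
\end{lemma}

\begin{proof}
Suppose that $u\ne0$, and let $z=u(\gamma)^2/f_1(\gamma)\in L^\times$. We have
$f_j(\gamma)=f_1(\gamma)$, so $\fm_j=\fm_1$. This ideal contains
$f_j'(\gamma)-f_1'(\gamma)=a'(\gamma)u(\gamma)$. Hence $z\in\fr^{-1}$, and the product formula gives
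\[
  \prod_{v\in S}\prod_\gamma|z(\gamma)|_v\ge\Nm(\fr)^{-1}\gtrapprox(YT^w)^{-1}.
\]

Now let $v\in S$. By Definition \ref{def:type}(b), we have $\|f_j\|_\gamma\preceq\|f_1\|_\gamma$, so
$\|au\|_\gamma\preceq\|f_1\|_\gamma$. By (F2) and Lemma \ref{lem:bad}, it follows that
$|u(\gamma)|_v\preceq\kappa_vT_v\rho$. On the other hand, \eqref{eq:nearest} gives
\[
  |f_1(\gamma)|_v\succeq\rho^2\,T_v^{n-2}\,\delta_3\cdots\delta_n\ge\rho^2\,T_v^{n-2}\,\cC_v(f_1)^{-1/3},
\]
where the $\delta_i$ are measured from a root of $f_1$ nearest to $\gamma$. Thus
$|z(\gamma)|_v\preceq\kappa_v^2T_v^{4-n}\cC_v(f_1)^{1/3}$. Multiplying over $v$ and $\gamma$, and
using \eqref{eq:unclustered}, we find
\[
  1\lessapprox Y\bigl(T^{5-n}\cC(f_1)^{1/3}\bigr)^w\le Y^{1-w/3}\,T^{w(14-2n-\theta)/3}\le T^{-\theta}.
\]
This is impossible when $\eps$ is small in terms of $\theta$ and $T$ is large.
\end{proof}

\begin{lemma}\label{lem:group}
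Let $\mathcal J$ be a set of indices with $\eta_{jk}=1$ for all $j,k\in\mathcal J$. Then
$\#\mathcal J\lessapprox T$.
\end{lemma}

\begin{proof}
We may assume that $\#\mathcal J\ge2$ and, after relabeling, that $1\in\mathcal J$. For
$j,k\in\mathcal J\setminus\{1\}$, put $y_j=y(G_{1j})$ and $\Delta_{jk}=\Delta(G_{1j},G_{1k})$. Since
$G_{1j}$ is monic of degree $n$, the element $y_j$ determines $G_{1j}$ and hence $f_j$. In
particular $y_j\ne0$.

The leading terms in the numerator of $\Delta_{jk}$ cancel, so $\deg\Delta_{jk}\le3$. By
\eqref{eq:square}, the polynomial $\Delta_{jj}\Delta_{kk}-\Delta_{jk}^2$ vanishes at $\alpha$. Its
degree is at most $6<n$, so it is zero. Thus the $\Delta_{jj}$ all lie in one square class of
$\QQ(x)^\times$.

By Proposition \ref{prop:root}(iii) and (F2), we have $P^2\Delta_{jj}\in\ZZ[x]$ and
$\|P^2\Delta_{jj}\|_T\lessapprox T^4$. By unique factorization in $\ZZ[x]$, we can write
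\[
  P^2\Delta_{jj}=\ell_j^2\,\Delta_0,
\]
where $\Delta_0\in\ZZ[x]$ is squarefree and independent of $j$, and $\ell_j\in\ZZ[x]$ has degree at
most $1$. After adjusting the signs of the $\ell_j$, there is a single $y_0\in K$ with
$y_0^2=\Delta_0(\alpha)$ and $Py_j=\ell_j(\alpha)y_0$ for all $j$. So $y_0\in\OO_K$, and $\ell_j$
determines $f_j$.

Suppose that $y_0\in\ZZ$. Then $G_{1j}=f_1+a\ell_jy_0/P$, and hence
$f_j=G_{1j}*G_{1j}=f_1+2a\ell_jy_0/P$. This contradicts Lemma \ref{lem:linear}.

So $y_0\notin\ZZ$, and $\diam_\infty(y_0)\ge\lambda(K)>T/2$. It follows that
$\|\Delta_0\|_T\gtrapprox T^2$, and then $\|\ell_j\|_T\lessapprox T$ by (F2). There are
$\lessapprox T$ such integer polynomials of degree at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
The coefficient of $x^n$ in $g*h$ defines a symmetric bilinear form $\eta$ on $V$, with
$\eta(G_{1j},G_{1k})=\eta_{jk}$. Let $V_0$ be its radical, and let $r=\dim V/V_0$. By Lemma
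\ref{lem:dimension}, we have $r\le4$. Group the indices $k$ according to the class of $G_{1k}$ in
$V/V_0$.

Choose $j_1,\dots,j_r$ so that the $G_{1j_i}$ form a basis of $V/V_0$. The group of $k$ is
determined by the vector $(\eta_{j_1k},\dots,\eta_{j_rk})$. By Proposition \ref{prop:root}(ii),
applied with $f_{j_i}$ in place of $f_1$, each coordinate lies in a set of size
$\lessapprox T^{1/2}$. The relation $\eta_{kk}=1$ is a nontrivial quadratic equation in these
coordinates. So there are $\lessapprox T^{(r-1)/2}$ groups.

If $r=4$, then $V_0=0$ and each group has one element, so the total is $\lessapprox T^{3/2}$. If
$r\le3$, there are $\lessapprox T$ groups. Within a group we have $\eta_{jk}=\eta_{jj}=1$, so each
group has $\lessapprox T$ elements by Lemma \ref{lem:group}.
\end{proof}

\section{Counting fields}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The $\AA^1$-height is comparable to $\lambda(K)$. By dyadic summation, it suffices to count the
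primitive fields with $T/2<\lambda(K)\le T$ and $|\Disc(K)|\le X$, for $T$ large. If there are
any, then $X\gg T^{2n-2}$ by \eqref{eq:minkowski}. After enlarging $X$ by a constant factor, we may
write $X=YT^{2n-2}$ with $Y\ge1$. Note that
\[
  XT^{(n-1)(n-4)/2}=YT^{n(n-1)/2}.
\]

Fix $0<\theta<1$, and choose a minimal generator of each field. Its minimal polynomial $f$, taken
up to translation, determines the field. By Proposition \ref{prop:cluster} with
$\Sigma=T^{n-1-\theta}/Y$, the number of fields for which \eqref{eq:unclustered} fails is
\[
  \lessapprox T^{(n-1)(n+2)/2}/\Sigma=YT^{n(n-1)/2+\theta}.
\]
If any fields remain, then $Y\le T^{n-1}$, because $\cC(f)\ge1$. So Sections \ref{sec:adjoint}
to \ref{sec:unique} apply. By Propositions \ref{prop:types} and \ref{prop:unique}, the number of
remaining fields is
\[
  \lessapprox YT^{n(n-1)/2-2}\cdot T^2.
\]
Since $\theta$, and then $\eps$, can be taken arbitrarily small, the theorem follows.
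\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:minkowski}, a primitive field with $|\Disc(K)|\le X$ has $\AA^1$-height
$\ll X^{1/(2n-2)}$. By Theorem \ref{thm:two}, there are $\ll X^{1+(n-4)/4+\eps}=X^{n/4+\eps}$ such
fields. Schmidt's argument \cite{Schmidt} shows that the number of imprimitive fields of degree
$n$ with $|\Disc(K)|\le X$ is $\ll X^{(n+4)/8+\eps}$; see also \cite[\S1]{BSW} and
\cite[\S2]{AGH}. As $(n+4)/8<n/4$, this completes the proof.
\end{proof}

\end{document}
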